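\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\St}{\mathbb S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Det}{Det}

\begin{document}

\title{Arctic curves of the Aztec diamond in a layered medium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the limit shape of domino tilings of the Aztec diamond when the weights depend on the row through an arbitrary stationary ergodic sequence, bounded away from zero and infinity. The answer is expressed through the density of states of a Jacobi matrix and the solution of one linear integral equation, and the arctic curves are envelopes of explicit families of lines. Every spectral gap produces a gaseous facet, so that quasi-periodic weights can produce infinitely many. A positive Lyapunov exponent on the spectrum produces a fourth, glassy phase. For independent weights it cuts the liquid region in two, and in it the limit shape is a curved cylinder, which is impossible for periodic weights. The proof combines a variational principle with a maximum principle for an elliptic equation whose conductivity is the square of the Lyapunov exponent.
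\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A random domino tiling of a large Aztec diamond is frozen near the four corners and disordered inside the inscribed circle \cite{JPS,CEP}. The Tangent Method of Colomo and Sportiello \cite{CS} predicts such arctic curves as envelopes of lines. Di Francesco and Lapa \cite{DFL} carried it out for the Aztec diamond and three other path models. They closed by asking about interacting paths, and about paths whose steps have position dependent weights. For interacting paths, the predictions have since been proved for the six-vertex model in a range of parameters \cite{Ag1,MV}. This paper concerns the second question.

For periodic weights the answer is known. Bubbles of a third, gaseous phase appear \cite{KOS,DFSG}, and the limit shape of the Aztec diamond is described by a compact Riemann surface, with one bubble for each handle \cite{BB}. The same holds for Fock's weights, which are special quasi-periodic weights built from such a surface \cite{BdT,BoBo}. Random weights on the Aztec diamond have been treated when they preserve an algebraic structure: Schur generating functions in \cite{BPZ}, and invariance under domino shuffling in \cite{DVP}. Moulard and Toninelli \cite{MT} considered instead independent weights that are constant along rows. They computed the free energy on the torus and found regions of the phase diagram that fit none of the three known phases. They left open the nature of these regions and the effect of the disorder on limit shapes.

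Here we find the limit shape for all weights of this layered type, whether periodic, quasi-periodic or random. Give weight $1$ to horizontal dominos and weight $b_j$ to vertical dominos centered at height $j$, where $(b_j)$ is stationary and ergodic and $\log b_j$ is bounded. Let $\rho$ be the density of states of the Jacobi matrix with off-diagonal entries $b_j$, written in the variable $s$ with energy $2\sinh(s/2)$, and let $\beta=\E\log b_0$. We show that the \emph{velocity equation}
\begin{equation}\label{vel}
\int\log\Big|2\sinh\frac{r-s}2\Big|\,\big(v(s)-v(r)\big)\,d\rho(s)+\beta\,v(r)=\frac r2\qquad(r\in\R)
\end{equation}
has a unique bounded, continuous, odd solution. The roots $w$ of
\begin{equation}\label{root}
\int\coth\frac{w-s}2\,\big(v(s)-x\big)\,d\rho(s)=\tau,\qquad 0<\Im w\le\pi,
\end{equation}
all have the same imaginary part $\vartheta(\tau,x)$, and we set $\vartheta=0$ if there is no root. Our main result, Theorem \ref{main}, is that the rescaled height function converges on $|t|+|x|\le1$ to
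\begin{equation}\label{shape}
h(t,x)=\frac{|x|}2+\frac1{2\pi}\int_{|x|}^{1-|t|}\vartheta(\tau,x)\,d\tau .
\end{equation}
The phases can then be read from the spectral theory of the Jacobi matrix. Gaps give gaseous facets. Absolutely continuous spectrum lets the liquid reach the vertical axis. Where the Lyapunov exponent is bounded below on the spectrum, the paths are pinned to the rows and $h$ depends on $x$ alone without being affine. We call this phase a glass, after the Bose glass predicted for flux lines among columnar defects \cite{NV,HN}.

There are two obstacles.
\begin{itemize}
\item There is no spectral curve. The measure $\rho$ may be singular and its support may be a Cantor set. The analysis of \eqref{root} rests instead on the monotonicity of $v$, which we derive from a maximum principle in the complex plane.
\item The boundary of the glass is a free boundary along which the slope varies. Equation \eqref{vel} is the matching condition across the glass, and we use it to construct a divergence-free field that certifies optimality in all phases at once.
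\end{itemize}
Equation \eqref{vel} has the form of the effective velocity equation for soliton gases and the Toda lattice \cite{El,Ag2}, which explains its name. Such equations were studied by potential theory in \cite{KT}. We also rely on the description of limit shapes by critical values of harmonic functions \cite{KO,KP,BB}, and on the idea of checking optimality by extending a divergence-free field into the facets \cite{ADPZ,BoBo}.

Section \ref{prelim} sets up the model and the Jacobi matrix. In Section \ref{varsec} we compute partition functions and prove a variational principle. Section \ref{velsec} solves the velocity equation, and Section \ref{shapesec} identifies the limit shape. In Section \ref{arcsec} we derive the arctic curves and the phase diagram, and treat independent and quasi-periodic weights. Section \ref{concl} lists what remains open.

\section{Preliminaries}\label{prelim}

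\subsection{The model and its height function}

The Aztec diamond of size $n$ is the union of the unit lattice squares, or cells, contained in $|X|+|Y|\le n+1$. Row $j$ is the strip $j\le Y\le j+1$. A horizontal domino has weight $1$, and a vertical domino in rows $j-1$ and $j$ has weight $b_j>0$. Throughout, $b=(b_j)_{j\in\Z}$ is stationary and ergodic, and $|\log b_j|$ is bounded by a constant. For fixed $b$, let $\mathbb P_n$ give each tiling a probability proportional to the product of its weights. In the large Schr\"oder path formulation of \cite[Section 3]{DFL}, the up and down steps now have weights that depend on their height. A weight $a_j$ for the horizontal dominos of row $j$ can be absorbed by the change $b_j\to b_j/\sqrt{a_{j-1}a_j}$, so the weights of \cite{MT} are included.

Color the cells as a chessboard. The height function $\eta$ of a tiling is defined on lattice vertices. Along an edge with a black cell on its left, it changes by $-\frac34$ if the edge bisects a domino and by $+\frac14$ otherwise. We choose the coloring and the additive constant so that $\eta=|Y|/2+O(1)$ on the boundary. We interpolate and set $h_n(t,x)=\eta(nt,nx)/n$. Let
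$$\Diamond=\{|t|+|x|\le1\},\qquad \cN=\{p\in\R^2:|p_1|+|p_2|\le\tfrac12\}.$$
A Lipschitz function $g$ on $\Diamond$ is \emph{admissible} if $\nabla g\in\cN$ almost everywhere and $g=|x|/2$ on $\partial\Diamond$. We use two standard facts \cite{Th,CKP}.
\begin{itemize}
\item[(H1)] Height functions that agree modulo $1$ are closed under pointwise maximum and minimum. The admissible functions are exactly the uniform limits of the $h_n$.
\item[(H2)] On a lattice square, the largest height function with the boundary values of $\eta$ is $\min_{y'}\big(\eta(y')+\frac12\|y-y'\|_\infty\big)+O(1)$, where $y'$ runs over the boundary. The smallest is given by the symmetric formula.
\end{itemize}

\subsection{The Jacobi matrix}\label{jac}

Let $(J\psi)_j=b_{j+1}\psi_{j+1}+b_j\psi_{j-1}$ on $\ell^2(\Z)$. We parametrize the energy by $E=2\sinh(w/2)$ and write $w=r+i\theta$. The following facts are classical, see \cite[Chapter 5]{Te}.

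The density of states $\rho$, in this variable, is an even probability measure on $\R$ without atoms. Its compact support $\Sigma$ corresponds to the almost sure spectrum of $J$. The Lyapunov exponent is given by the Thouless formula, which by evenness of $\rho$ reads
\begin{equation}\label{thouless}
L(w)=\int\log\Big|2\sinh\frac{w-s}2\Big|\,d\rho(s)-\beta,\qquad\beta=\E\log b_0 .
\end{equation}
It is nonnegative, and positive off the spectrum. For nonreal $E$, let $\psi$ be the solution of $J\psi=E\psi$ that is square summable at $+\infty$. Then $m_j=\psi_{j+1}/\psi_j$ is stationary, $\log|m_j|$ is bounded, and $\E\log|m_0|=-L(w)$.

On the strip $\St=\{0<\Im w<\pi\}$ we define
$$\kappa(w)=\log\Big(-2i\sinh\frac w2\Big),\qquad\Lambda(w)=\int\kappa(w-s)\,d\rho(s)-\beta,$$
with the principal logarithm, so that $\Re\Lambda=L$. The function $\Im\Lambda$ is continuous on $\overline\St$. It vanishes on $\R+i\pi$, and equals $\pi(\frac12-N(r))$ on $\R$, where $N(r)=\rho((-\infty,r])$. Since $2\Re\kappa(r+i\theta)=\log(2\cosh r-2\cos\theta)$, the function $L(r+i\theta)$ is strictly increasing in $\theta\in[0,\pi]$, and
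\begin{equation}\label{Lbounds}
L(r+i\theta)=\frac{|r|}2+O(1),\qquad\int_0^\pi|\partial_rL(r+i\theta)|\,d\theta\le\frac\pi2 .
\end{equation}

We will also use smoothed data. Let $\chi_\eps$ be a smooth even probability density supported in $[-\eps,\eps]$, where $0<\eps<1$. Set $\rho_\eps=\rho*\chi_\eps$ and $\beta_\eps=\beta-\eps$. Formula \eqref{thouless} then gives $L_\eps=L*\chi_\eps+\eps\ge\eps$. Objects built from $(\rho_\eps,\beta_\eps)$ carry the index $\eps$. We omit it in the subsections entitled ``Smooth case''. The smoothed data need not come from any weights.

\section{Partition functions and the variational principle}\label{varsec}

\subsection{Free energy}

For $B\in\R^2$ let
\begin{equation}\label{Fdef}
F(B)=\frac\beta2+\frac1{2\pi}\int_0^\pi\max\big(L(-2B_2+i\theta),|B_1|\big)\,d\theta .
\end{equation}
For independent weights, this is the free energy on the torus found in \cite{MT}.

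\begin{lemma}\label{Flem}
The function $F$ is convex and $C^1$, and $F(B)-\frac12\|B\|_\infty$ is bounded. Let $r=-2B_2$, and let $\theta$ be the length of $\{\theta'\in(0,\pi):L(r+i\theta')<|B_1|\}$. Then
\begin{equation}\label{gradF}
\nabla F(B)=\Big(\sgn(B_1)\frac{\theta}{2\pi},\ \frac1\pi\Im\Lambda(r+i\theta)\Big).
\end{equation}
The same holds for $F_\eps$, and $|F_\eps-F|\le C\eps$.
\end{lemma}

\begin{proof}
The function $\max(L(w),|\Re\omega|)$ is plurisubharmonic in $(w,\omega)$. Its average over $\Im w$ depends only on the real parts, so it is convex. The two bounds follow from \eqref{Lbounds}. The derivative in $B_1$ is immediate. The derivative in $B_2$ is $-\frac1\pi\int_\theta^\pi\partial_rL\,d\theta'$, which the Cauchy--Riemann equations turn into \eqref{gradF}. Finally, $\theta$ is continuous in $B$ by dominated convergence, because $L$ is continuous in $\St$ and strictly increasing in $\theta'$.
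\end{proof}

The surface tension is $\sigma(p)=\sup_B\big(B\cdot p-F(B)\big)$. It is bounded, convex and lower semicontinuous on the polygon $\cN$, hence continuous there. Every interior point of $\cN$ is of the form $\nabla F(B)$.

\subsection{Partition function of a square}

Let $R$ be a square with sides parallel to the axes, and let $R_n$ be a lattice square of even side $M$ within distance $O(1)$ of $nR$. A configuration on $R_n$ is a covering of its cells by disjoint dominos, which may stick out. We tilt the weights as follows. A vertical domino gets a factor $e^{B_1}$ or $e^{-B_1}$ according as its black cell is at the bottom or the top. A horizontal domino gets $e^{B_2}$ or $e^{-B_2}$ according as its black cell is on the right or the left. By the definition of $\eta$, the total factor is $\exp\big(n^2B\cdot\int_R\nabla h_n+O(n)\big)$. Let $Z_B(R_n)$ be the sum of the tilted weights of all configurations.

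\begin{lemma}\label{box}
For almost every $b$, and all $B$ and $R$, we have $M^{-2}\log Z_B(R_n)\to F(B)$.
\end{lemma}

\begin{proof}
The tilted Kasteleyn operator acts on functions of the column $k$ and the row $j$ by
$$(K\psi)_{k,j}=e^{B_1}b_{j+1}\psi_{k,j+1}+e^{-B_1}b_j\psi_{k,j-1}-e^{-B_2}\psi_{k+1,j}+e^{B_2}\psi_{k-1,j}.$$
Write $(U\psi)_j=\psi_{j+1}$, and $(a_\pm)_j=a_{j\pm1}$ for a sequence $a$. On functions $e^{ik\theta/2}\psi_j$ the operator $K$ acts as
$$A(w)=e^{B_1}b_+U+e^{-B_1}b\,U^{-1}-E,\qquad E=2\sinh\frac w2,\quad w=-2B_2+i\theta .$$

\emph{Upper bound.} Stationary operators such as $A(w)$ belong to a finite von Neumann algebra with trace $\tr A=\E A_{00}$. The Fuglede--Kadison determinant \cite{FK} is defined by
$$\log\Det A=\inf_{\delta>0}\tr\log\max(|A|,\delta).$$
It is multiplicative. Being an infimum of continuous functionals, it is upper semicontinuous under bounded convergence in $L^2(\tr)$.

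There are $e^{O(n)}$ choices for the dominos that stick out of $R_n$. Given these, Kasteleyn's theorem expresses the remaining sum as the modulus of a minor of the black-by-white submatrix $K_n$ of $K$ on $R_n$, with $O(n)$ rows and columns deleted. For $0<\delta<1$, such a minor is at most $\delta^{-O(n)}\prod_l\max(s_l,\delta)$, where the $s_l$ are the $M^2/2$ singular values of $K_n$. Apply the ergodic theorem to the traces of powers of $K_nK_n^*$. It shows that the empirical law of the $s_l$ tends to the spectral law of $|A(w)|$, averaged over $\theta$, on an event that does not depend on $B$ or $R$. Letting $\delta\to0$, we bound $\limsup M^{-2}\log Z_B(R_n)$ by half the average of $\log\Det A(w)$ over $\theta$.

For a stationary sequence $a$ with $\log|a|$ bounded, one has (compare \cite{De})
\begin{equation}\label{bidiag}
\log\Det(1-aU^{\pm1})\le\max(0,\E\log|a_0|).
\end{equation}
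Indeed, conjugation by a bounded positive diagonal operator replaces $\log|a|$ by any of its Birkhoff averages. By semicontinuity we may therefore assume that $|a|$ is constant. The nonzero powers of the unitary $(a/|a|)U^{\pm1}$ have trace zero, so its spectral law is uniform, and Jensen's formula gives \eqref{bidiag}. For nonreal $E$, the relation $b_+m+b/m_-=E$ gives the factorization
$$A(w)=\Big(b_+-e^{-B_1}\frac b{m_-}U^{-1}\Big)\big(e^{B_1}U-m\big).$$
The upper bound follows, since by \eqref{bidiag}
$$\log\Det A(w)\le\beta+\max(0,L-B_1)-L+\max(0,L+B_1)=\beta+\max(L,|B_1|).$$

\emph{Lower bound.} Up to a factor $e^{O(n)}$, $Z_B(R_n)$ is at least the tilted partition function of the torus obtained from $R_n$. The latter is at least $|\det K|^{1/2}$, where $K$ acts on all cells of the torus and $B$ is replaced by $B+i\varphi$ for any $\varphi\in\R^2$. Here we use that the two color blocks of $K$ are exchanged by a horizontal translation. The determinant is a product of $M$ Fourier blocks, each of the form $\gamma(E)-2\alpha\cosh M(B_1+i\varphi_1)$, where $\alpha$ is the product of the $M$ weights $b_j$.

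Let $D(B_1,E)$ be the average over $\varphi_1$ of the logarithm of the modulus of a block. It is convex and even in $B_1$, and at least $\log\alpha+M|B_1|$ by Jensen's formula. For $B_1=0$ the block is the characteristic polynomial of a Hermitian matrix whose eigenvalue distribution tends to the density of states. Hence, for nonreal $E$,
$$\liminf M^{-1}D(B_1,E)\ge\beta+\max(L(w),|B_1|).$$
Averaging over $\varphi_2$ makes $\theta$ uniform in each block, and Fatou's lemma concludes the proof.
\end{proof}

\subsection{Variational principle}

Set $I(g)=\int_\Diamond\sigma(\nabla g)$. By convexity and compactness, $I$ attains its minimum on admissible functions. The next proof follows the scheme of \cite{CKP}.

\begin{thm}\label{var}
For almost every $b$ and every $\delta>0$ there is $c>0$ such that, for large $n$, the function $h_n$ is uniformly within $\delta$ of a minimizer of $I$ with probability at least $1-e^{-cn^2}$.
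\end{thm}

\begin{proof}
Let $D$ be $\Diamond$ or a square. Let $W_n(g,\delta)$ be the total untilted weight of the configurations on $D$ with $\|h_n-g\|_\infty\le\delta$, up to an additive constant if $D$ is a square.

\emph{Step 1.} Cut $D$ along a grid of mesh $a$ and fix the dominos that cross the grid, in one of $e^{O(n)}$ ways. By Lemma \ref{box}, for any $B$, a full grid square $R$ contributes at most
$$\exp n^2\Big(|R|F(B)-B\cdot\int_R\nabla g+O(\delta)+o(1)\Big).$$
The incomplete squares contribute $e^{O(a)n^2}$. Optimizing $B$ in each square and letting $a\to0$ gives
\begin{equation}\label{upper}
\lim_{\delta\to0}\limsup_{n\to\infty}n^{-2}\log W_n(g,\delta)\le-\int_D\sigma(\nabla g).
\end{equation}

\emph{Step 2.} Let $D=R$, and let $\ell$ be affine with slope $p=\nabla F(B)$. As $F$ is $C^1$, we have $B\cdot q-\sigma(q)<F(B)$ for $q\ne p$. By \eqref{upper}, compactness and Lemma \ref{box}, the configurations that are not within $\delta$ of $\ell$ make up a vanishing fraction of $Z_B(R_n)$. Hence, for every $\delta>0$,
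\begin{equation}\label{flat}
\liminf_{n\to\infty}n^{-2}\log W_n(\ell,\delta)\ge-|R|\,\sigma(p).
\end{equation}

\emph{Step 3.} We show that the partition function of the diamond is at least $e^{-n^2I(g)-o(n^2)}$ for each admissible $g$. After mixing $g$ with a small proportion of the admissible function $(1+x^2-t^2)/4$, we may assume that $\nabla g$ is interior to $\cN$ almost everywhere. Fix $\gamma>0$. By Vitali's theorem, all but an area $\gamma$ of $\Diamond$ is covered by finitely many disjoint squares $R$ with the following property. If $a$ is the side of $R$, there is an affine $\ell$ of slope $p$ such that $d=\frac12-|p_1|-|p_2|>0$, that $|g-\ell|\le\gamma da$ on $R$, and that $\sigma(p)$ is within $\gamma$ of the mean of $\sigma(\nabla g)$ on $R$.

Take height functions $\eta_n$ of the diamond that approximate $g$, and keep them outside the squares. In each $R_n$, take a configuration counted by $W_n(\ell,\gamma da)$. Truncate its height function between the smallest and the largest height functions that have the boundary values of $\eta_n$. By (H2), this changes it only within distance $3\gamma an$ of $\partial R_n$, so the truncation costs at most a factor $e^{C\gamma a^2n^2}$ in total weight. By (H1) the result is a tiling of the diamond. The claim follows from \eqref{flat} as $\gamma\to0$.

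The theorem follows from Step 3, from \eqref{upper} and from the compactness of the set of admissible functions.
\end{proof}

\section{The velocity equation}\label{velsec}

\subsection{The action}

Given a bounded odd function $v$, we define
\begin{equation}\label{action}
\Lambda_v(w)=\int\kappa(w-s)\,v(s)\,d\rho(s),\qquad S_{\tau,x}(w)=x\Lambda(w)-\Lambda_v(w)+\frac{\tau w}2 .
\end{equation}
Equation \eqref{root} reads $S'_{\tau,x}(w)=0$. Since $\int v\,d\rho=0$, we have
\begin{equation}\label{ends}
2S'_{\tau,x}(w)\to\tau\pm x\qquad(\Re w\to\pm\infty).
\end{equation}
The velocity equation reads $Lv-\Re\Lambda_v=-r/2$, or equivalently
\begin{equation}\label{vel2}
\Re S_{1,x}=(x-v)L .
\end{equation}

Suppose that $v$ is nonincreasing and that $x=v(r_x)$. We write $z=e^w$, $u=e^s$ and $u_x=e^{r_x}$, so that $\St$ becomes the upper half-plane $\HH$. Set
\begin{equation}\label{taustar}
\tau_*(x)=\int\coth\frac{|r_x-s|}2\,|v(s)-x|\,d\rho(s).
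\end{equation}
If this is finite, the formula $\coth\frac{w-s}2=1+\frac{2u}{z-u}$ gives
\begin{equation}\label{ident}
2S'_{\tau,x}(w)=\tau-\tau_*(x)+(z-u_x)\,G_x(z),\qquad G_x(z)=\int\frac{d\mu_x(u)}{z-u},
\end{equation}
where $d\mu_x=2u\,\frac{v(s)-x}{u_x-u}\,d\rho(s)$ is a finite \emph{positive} measure.

\begin{thm}\label{velthm}
Equation \eqref{vel} has a unique bounded, continuous, odd solution $v$. It is a decreasing homeomorphism from $\R$ onto $(-1,1)$, and $\tau_*(x)\le1$ for all $x\in(-1,1)$. Moreover $v_\eps\to v$ uniformly.
\end{thm}

The proof occupies the next two subsections. Both use the following remark. Since $\Re\kappa(r-s)=\log|e^r-e^s|-(r+s)/2$, the operator $\mathcal Df=Lf-\Re\Lambda_f$ satisfies, for odd $f$,
\begin{equation}\label{energy}
\int f\,\mathcal Df\,d\rho=\int Lf^2\,d\rho+\iint\log\frac1{|e^r-e^s|}\,f(r)f(s)\,d\rho(r)\,d\rho(s).
\end{equation}
The last term is the logarithmic energy of a signed measure of total mass zero. It is positive unless $f\rho=0$.

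\subsection{Smooth case}

\begin{lemma}\label{smoothv}
For the smoothed data, \eqref{vel} has a smooth odd solution with $v'<0$ and $v(\pm\infty)=\mp1$, the limits being uniform in $\eps$. It satisfies
\begin{equation}\label{width}
1-\tau_*(x)=2L(r_x)\,|v'(r_x)|>0 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{energy}, $\mathcal D\ge\eps$ on the odd functions in $L^2(\rho)$, so $\mathcal Dv=-r/2$ has a solution there. We extend it to $\overline\St$ by
$$v(w)=\frac{\Re\Lambda_v(w)-\frac12\Re w}{L(w)} .$$
Then \eqref{vel2} holds on $\overline\St$. Convolution with a logarithmic kernel gains one Sobolev derivative, so $v$ is smooth on $\R$, and hence on $\overline\St$. For large $|\Re w|$ the function $\Re\Lambda_v$ is bounded, so $v\to\mp1$ as $\Re w\to\pm\infty$.

The functions $L$ and $vL$ are harmonic in $\St$. Their $\theta$-derivatives are $\pi\rho$ and $\pi v\rho$ on $\R$, and vanish on $\R+i\pi$. Therefore
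\begin{equation}\label{conduct}
\operatorname{div}(L^2\nabla v)=0\ \text{ in }\St,\qquad\partial_\theta v=0\ \text{ on }\partial\St .
\end{equation}
By the maximum principle and Hopf's lemma, $v$ has no local extremum in $\overline\St$. Thus $|v|<1$, which makes the limits at $\pm\infty$ uniform in $\eps$. It also follows that, for $|x|<1$, every component of $\{v>x\}$ reaches the left end of $\overline\St$ and every component of $\{v<x\}$ reaches the right end. Suppose that $v(r)<x<v(r')$ for real $r<r'$. A path from $r'$ to the left end must meet a path from $r$ to the right end, a contradiction. So $v$ is nonincreasing on $\R$. (Level set arguments of this kind are classical for planar elliptic equations \cite{AM}.)

Fix $r_x\in\R$, and let $x=v(r_x)$ and $f=(x-v)L$. By \eqref{vel2} and \eqref{ident},
$$2f'(r)=1-\tau_*(x)+(e^r-u_x)\Re G_x(e^r).$$
At $r=r_x$ this is the equality in \eqref{width}. Suppose that $v'(r_x)=0$. Then $\tau_*(x)=1$, and by monotonicity $f(r)=a(r-r_x)^3+O((r-r_x)^4)$ with $a\ge0$. It follows that $(\Re G_x)'(u_x)\ge0$. But $\mu_x$ is nonzero, and its smooth density vanishes to second order at $u_x$. So this derivative equals $-\int(u-u_x)^{-2}d\mu_x<0$. Hence $v'<0$.
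\end{proof}

\subsection{General case}

By Helly's theorem, along a subsequence, $v_\eps$ converges pointwise on $\R$ to an odd nonincreasing $v$ with $v(\pm\infty)=\mp1$. Since $\rho$ has no atoms, $v_\eps\rho_\eps\to v\rho$ weakly.

Suppose that $r_\eps\to r$ and $x_\eps=v_\eps(r_\eps)\to x$. We claim that
\begin{align}
\int\coth\frac{|r-s|}2\,|v(s)-x|\,d\rho(s)&\le\liminf\tau_{*,\eps}(x_\eps)\le1,\label{limA}\\
\int\Re\kappa(r-s)\,(v(s)-x)\,d\rho(s)+\beta x&=\frac r2 .\label{limB}
\end{align}
The first line follows from \eqref{width} by lower semicontinuity. For the second, the bound $\tau_{*,\eps}\le1$ shows that the range $|s-r_\eps|<\delta$ contributes $O(\delta|\log\delta|)$ to the smoothed equation \eqref{vel}, uniformly in $\eps$. We may therefore pass to the limit in it.

Suppose that $v$ jumps at $r$. Then \eqref{limA} and \eqref{limB} hold for two different values of $x$, which gives $\int|r-s|^{-1}d\rho(s)<\infty$ and $L(r)=0$. By dominated convergence,
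$$L(r+i\theta)=\frac12\int\log\Big(1+\frac{\sin^2(\theta/2)}{\sinh^2((r-s)/2)}\Big)\,d\rho(s)=o(\theta).$$
This contradicts Harnack's inequality for the positive harmonic function $L$ on $\St$. So $v$ is continuous, the convergence is uniform, and \eqref{limB} is the velocity equation.

Suppose that $v=x$ on an interval. Then $S'_{1,x}$ is analytic and real on that interval, and vanishes there by \eqref{vel2}. So it vanishes identically, contrary to \eqref{ends}. Thus $v$ is strictly decreasing, and \eqref{limA} gives $\tau_*\le1$.

Finally, by \eqref{energy}, two bounded odd solutions agree $\rho$-almost everywhere. If they are continuous they agree on $\Sigma$, and they agree off $\Sigma$ because $L>0$ there. In particular the limit does not depend on the subsequence. Theorem \ref{velthm} is proved.\qed

\medskip
From now on $v$ is this solution and $r_x=v^{-1}(x)$. Note that $S'_\eps\to S'$ locally uniformly off $\Sigma$. Also $\Im S_\eps\to\Im S$ and $\Im\Lambda_\eps\to\Im\Lambda$ uniformly on $\overline\St$. Indeed $\Im\kappa(w-s)$ is bounded and monotone in $s$, and the distribution functions of $\rho_\eps$ and $v_\eps\rho_\eps$ converge uniformly.

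\section{The limit shape}\label{shapesec}

\subsection{The saddle point}

We select a point of $\overline\St$ that acts as the saddle point of $S_{\tau,x}$ in every phase. The selection rule comes from the factorization of generalized Nevanlinna functions \cite{DLLS}. We give a direct proof, because its construction is needed afterwards.

\begin{lemma}\label{saddle}
Let $|x|<\min(\tau,1)$. There is a unique $w(\tau,x)\in\overline\St$ such that, with $z_0=e^{w(\tau,x)}$, the function
\begin{equation}\label{factor}
H(z)=2S'_{\tau,x}(\log z)\,\frac{z-u_x}{(z-z_0)(z-\bar z_0)}
\end{equation}
is holomorphic with negative imaginary part on $\HH$. It has the following properties.
\begin{itemize}
\item[(i)] It is continuous in $(\tau,x)$, and $w_\eps\to w$ locally uniformly.
\item[(ii)] If $\tau\ge\tau_*(x)$, then $w(\tau,x)=r_x$.
\item[(iii)] If $w(\tau,x)$ is not real, it is a root of \eqref{root}. Every root of \eqref{root} has the imaginary part of $w(\tau,x)$. If $w(\tau,x)\in\St$, it is the only root and it is simple.
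\end{itemize}
\end{lemma}

\begin{proof}
Suppose that two points $z_1\ne z_2$ qualify. The quotient of the two functions $H$ has no zero or pole in $\HH$, so $z_1$ and $z_2$ are real. The quotient is then $\big((z-z_2)/(z-z_1)\big)^2$, which is negative on a half circle. This is impossible for a quotient of two numbers in the lower half-plane. This proves uniqueness.

If $\tau\ge\tau_*(x)$, the choice $z_0=u_x$ gives $H=G_x+(\tau-\tau_*)/(z-u_x)$ by \eqref{ident}. This proves existence in that case, and (ii).

Now take the smoothed data and let $c=\tau_*(x)-\tau>0$. Then $G_x$ is bounded and continuous on $\overline\HH$. For $\delta>0$, the map $z\mapsto u_x+c/(G_x(z)-i\delta)$ sends $\HH$ into a compact subset of $\HH$, so it has an attracting fixed point $z_\delta$. By \eqref{ident}, this is a simple zero of
\begin{equation}\label{perturb}
2S'_{\tau,x}(\log z)-i\delta(z-u_x)=(z-u_x)\big(G_x(z)-i\delta\big)-c .
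\end{equation}
Multiply \eqref{perturb} by $(z-u_x)/\big((z-z_\delta)(z-\bar z_\delta)\big)$. The product is bounded and holomorphic on $\HH$. At a real point $u$ its imaginary part is $(u-u_x)^2(\Im G_x(u)-\delta)/|u-z_\delta|^2\le0$. So its imaginary part is nonpositive on $\HH$.

At $z_\delta$ we have $2\Re S'_{\tau,x}=-\delta\Im z_\delta<0$. The limits in \eqref{ends} are positive and uniform in $\eps$. Hence $\log z_\delta$ is bounded, uniformly in $\delta$ and $\eps$ and locally uniformly in $(\tau,x)$. The same is true of $r_x$. The defining property of $z_0$ is preserved by limits in $\delta,\eps,\tau,x$: a limit of the functions $H$ has nonpositive imaginary part, and it is nonconstant because it is nonzero and vanishes at infinity. Letting $\delta\to0$ and then $\eps\to0$ proves existence. Compactness and uniqueness give (i), and also show that $\log z_\delta\to w_\eps$ locally uniformly as $\delta\to0$.

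Finally, $H(z)=O(1/z)$ at infinity, so $H$ is the Cauchy transform of a positive measure on $\R$. By \eqref{factor} this measure is carried by $e^\Sigma\cup\{z_0\}$. Thus $H$ has no zero in $\HH$, and none on $(-\infty,0)$ unless $z_0<0$. In the last case it has at most a simple pole at $z_0$. This proves (iii).
\end{proof}

\subsection{Smooth case}

\begin{lemma}\label{calib}
For the smoothed data, let $\tau=1-|t|$ and $w=w(\tau,x)$. The function $h(t,x)=\frac1\pi\Im S_{\tau,x}(w)$ is admissible, and
\begin{equation}\label{gradh}
\nabla h=\Big(-\sgn(t)\frac{\Im w}{2\pi},\ \frac1\pi\Im\Lambda(w)\Big).
\end{equation}
There is a divergence-free vector field $B$ in the interior of $\Diamond$, locally bounded uniformly in $\eps$, such that $\nabla h=\nabla F(B)$ almost everywhere.
\end{lemma}

\begin{proof}
Consider the continuous function $\Phi(\tau,x)=S_{\tau,x}(w(\tau,x))$. In the region $\tau<\tau_*(x)$, the point $w_\delta=\log z_\delta$ is a nondegenerate critical point of $S_{\tau,x}(w)-\frac{i\delta}2(e^w-u_xw)$. So it is smooth in $(\tau,x)$, and the critical value has differential $\frac12w_\delta\,d\tau+(\Lambda(w_\delta)+O(\delta))\,dx$. Letting $\delta\to0$, we see that $\Phi$ is $C^1$ in this region, with
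\begin{equation}\label{dPhi}
d\Phi=\tfrac12w\,d\tau+\Lambda(w)\,dx .
\end{equation}
In the region $\tau_*(x)\le\tau\le1$ we have $w=r_x$, and \eqref{vel2} gives
\begin{equation}\label{pinPhi}
\Phi=\frac{(\tau-1)\,r_x}2+\frac{i\pi}2\int|x-v|\,d\rho .
\end{equation}
Here \eqref{dPhi} still holds, except that by \eqref{width}
$$\partial_x\Re\Phi=\frac{1-\tau}{2|v'(r_x)|}\in[0,L(r_x)].$$
The two regions are separated by a smooth graph. So $\Phi$ is locally Lipschitz, and \eqref{gradh} holds.

Let $\phi(t,x)=-\sgn(t)\Re\Phi(1-|t|,x)$. By \eqref{pinPhi}, $\phi$ tends to $0$ on both sides of the axis $t=0$, so it is locally Lipschitz. This matching is the purpose of the velocity equation. The field $B=(\partial_x\phi,-\partial_t\phi)$ is therefore divergence-free. It satisfies $-2B_2=\Re w$. Moreover $-\sgn(t)B_1$ lies in $[0,L(w)]$, and equals $L(w)$ unless $w$ is real. So the point $r+i\theta$ of Lemma \ref{Flem} is $w$, and $\nabla F(B)=\nabla h$. The local bounds on $B$ follow from those on $w$.

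In particular $\nabla h\in\cN$, so $h$ extends to $\Diamond$ and is $\frac12$-Lipschitz for $\|\cdot\|_\infty$. By \eqref{pinPhi}, $h(0,\pm1)=\frac12$. For small $\tau$ we have $2S'_{\tau,0}(i\pi)=\tau+\int v(s)\tanh(s/2)\,d\rho<0$. By \eqref{ends} there is then a root on $\R+i\pi$, so $\Im w=\pi$ and $h=\tau/2$. Thus $h(\pm1,0)=0$. These four corner values and the Lipschitz bound force $h=|x|/2$ on $\partial\Diamond$.
\end{proof}

\subsection{General case}

\begin{thm}\label{main}
Let $b$ be stationary and ergodic with $\log b_j$ bounded. With $\tau=1-|t|$, set
\begin{equation}\label{hdef}
h(t,x)=\frac1\pi\Im S_{\tau,x}\big(w(\tau,x)\big).
\end{equation}
This function is $C^1$ in the interior of $\Diamond$, and satisfies \eqref{gradh} and \eqref{shape}. For almost every $b$ and every $\delta>0$ there is $c>0$ such that, for all large $n$,
$$\mathbb P_n\big(\|h_n-h\|_\infty>\delta\big)\le e^{-cn^2}.$$
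\end{thm}

\begin{proof}
By Lemma \ref{saddle}(i), the functions $h_\eps$ of Lemma \ref{calib} and their gradients converge locally uniformly to \eqref{hdef} and \eqref{gradh}. The gradient is continuous across $t=0$ because $w$ is real there. So $h$ is $C^1$ and admissible. Integrating in $t$ and using Lemma \ref{saddle}(iii) gives \eqref{shape}. By Theorem \ref{var}, it remains to show that every minimizer $g$ of $I$ equals $h$.

The function $\Gamma(p,B)=\sigma(p)+F(B)-B\cdot p$ is continuous and nonnegative on $\cN\times\R^2$, and vanishes only when $p=\nabla F(B)$. Since $\nabla h_\eps=\nabla F_\eps(B_\eps)$ and $|F_\eps-F|\le C\eps$, we have $\Gamma(\nabla h_\eps,B_\eps)\le2C\eps$.

Fix $\delta>0$ and let $\Omega_\eps=\{|g-h_\eps|>\delta\}$. These sets lie in a fixed compact subset of the interior of $\Diamond$. Let $\tilde g$ be $g$ truncated between $h_\eps-\delta$ and $h_\eps+\delta$. It is admissible, so $I(g)\le I(\tilde g)$. Also $g-\tilde g$ has compact support, and $B_\eps$ is divergence-free. Hence
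$$\int_{\Omega_\eps}\sigma(\nabla g)\le\int_{\Omega_\eps}\sigma(\nabla h_\eps),\qquad\int_{\Omega_\eps}B_\eps\cdot\nabla(g-h_\eps)=0 .$$
It follows that
$$\int_{\Omega_\eps}\Gamma(\nabla g,B_\eps)\le\int_{\Omega_\eps}\Gamma(\nabla h_\eps,B_\eps)\to0 .$$
The fields $B_\eps$ are uniformly bounded on $\Omega_\eps$. So $\nabla g-\nabla F(B_\eps)$ and $\nabla h_\eps-\nabla F(B_\eps)$, restricted to $\Omega_\eps$, tend to zero in measure. Thus $\nabla(g-\tilde g)\to0$ in $L^1$, and $g-\tilde g\to0$ uniformly. We conclude that $|g-h|\le\delta$ for every $\delta>0$.
\end{proof}

\section{Arctic curves and phases}\label{arcsec}

The position of $w=w(1-|t|,x)$ in $\overline\St$ divides the interior of $\Diamond$ into phases. By Theorem \ref{main} they are as follows, where a gap is a bounded component of $\R\setminus\Sigma$.

\medskip
\begin{center}
\begin{tabular}{lll}
position of $w$ & phase & limit shape\\ \hline
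$\St$ & liquid & real analytic\\
$\R+i\pi$ & frozen, west and east & $h=(1-|t|)/2$\\
left or right of $\Sigma$ & frozen, north and south & $h=x/2$ or $h=-x/2$\\
a gap & gas & affine, of slope $(0,\frac12-N(w))$\\
$\Sigma$ & glass & $\nabla h=(0,\frac12-N(w))$
\end{tabular}
\end{center}

\subsection{The liquid region and its tangent lines}

Let $\cL$ be the liquid region, and write $P=\Lambda'$ and $Q=\Lambda_v'$.

\begin{thm}\label{arctic}
The region $\cL$ has two components, exchanged by $t\to-t$. The left one is the diffeomorphic image of $\St$ under
\begin{equation}\label{param}
x(w)=\frac{\Im Q(w)}{\Im P(w)},\qquad t(w)=2Q(w)-2x(w)P(w)-1 .
\end{equation}
Let $\mathcal I$ be $\R+i\pi$ or a component of $\R\setminus\Sigma$. The envelope of the lines
\begin{equation}\label{lines}
\frac{1+t}2+P(w)\,x=Q(w)\qquad(w\in\mathcal I)
\end{equation}
is an arctic curve: it lies in $\partial\cL$, and all nearby points outside $\cL$ belong to the frozen or gaseous facet attached to $\mathcal I$.
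\end{thm}

\begin{proof}
For $w\in\St$, the unique real solution $(\tau,x)$ of $S'_{\tau,x}(w)=0$ is \eqref{param}, with $\tau=1+t$. The number $x$ is the mean of $v$ for the measure $u|z-u|^{-2}d\rho$, so $|x|<1$. This also gives
$$\tau+x=\int\frac{2u\,(v-x)}{z-u}\,d\rho=\int\frac{2u\,(v-x)(u_x-u)}{|z-u|^2}\,d\rho>0 .$$
The symmetry $(w,x)\to(-\bar w,-x)$ gives $\tau-x>0$. By Lemma \ref{saddle}, we have $w=w(\tau,x)$ and $\tau<\tau_*(x)\le1$. So \eqref{param} is a bijection from $\St$ onto $\cL\cap\{t<0\}$. Its inverse is real analytic because the root is simple. The axis $t=0$ does not meet $\cL$, by Lemma \ref{saddle}(ii).

The formula for $x$ as a mean, and the inequalities $\tau>|x|$, extend continuously to $w_0\in\mathcal I$. There $x=Q'(w_0)/P'(w_0)$, which parametrizes the envelope of \eqref{lines}. By Lemma \ref{saddle}(i), the saddle point at this point of the envelope is $w_0$. For the same reason, the saddle point at nearby points lies in $\St\cup\mathcal I$.
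\end{proof}

\subsection{Gas and glass}

Define
$$h_0(x)=\frac12\int|x-v(s)|\,d\rho(s),\qquad\cP=\big\{(t,x):|x|<1,\ |t|\le1-\tau_*(x)\big\}.$$
The measure $h_0''$ is the image of the density of states under $v$.

\begin{thm}\label{pinned}
On $\cP$ we have $w=r_x$ and $h(t,x)=h_0(x)$. Moreover:
\begin{itemize}
\item[(i)] If $L$ is bounded below by a positive constant near $r_0\in\R$, then $v$ is bi-Lipschitz near $r_0$, and $(0,v(r_0))$ is an interior point of $\cP$.
\item[(ii)] Every gap gives a gaseous facet with nonempty interior, and distinct gaps give distinct slopes.
\item[(iii)] For Lebesgue almost every $r$ with $L(r)=0$, the point $(0,v(r))$ lies in the closure of $\cL$.
\end{itemize}
\end{thm}

By Kotani theory, the set $\{L=0\}$ in (iii) is the essential support of the absolutely continuous spectrum.

\begin{proof}
The first assertion follows from Lemma \ref{saddle}(ii) and \eqref{hdef}.

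(i) We use the similarity principle of Bers and Vekua. Extend $v_\eps$ evenly to negative $\theta$. On a small disc $D$ centered at $r_0$ we have $\ell\le L_\eps\le C$ for some $\ell>0$ and all small $\eps$. By \eqref{conduct}, the function $q_\eps=L_\eps\,\partial_wv_\eps$ is Lipschitz on $D$ and satisfies
$$\partial_{\bar w}q_\eps=-\frac{\partial_wL_\eps}{L_\eps}\,\overline{q_\eps}.$$
In $\St$, equation \eqref{vel2} shows that $-2q_\eps(w)$ is the smoothed $S'_{1,x}(w)$ evaluated at $x=v_\eps(w)$. Hence $|q_\eps|\le C/|\theta|$, and $q_\eps\ne0$ off $\R$ by Lemma \ref{saddle}. On $\R$, equation \eqref{width} gives
\begin{equation}\label{qreal}
4|q_\eps|=2L_\eps|v_\eps'|=1-\tau_{*,\eps}(v_\eps)\in(0,1].
\end{equation}

Let $\omega_\eps$ be the Cauchy transform over $D$ of $\partial_{\bar w}q_\eps/q_\eps$. Then $f_\eps=q_\eps e^{-\omega_\eps}$ is holomorphic and has no zeros in $D$. Since $|\partial_wL_\eps(w)|\le C\int(1+|w-s|^{-1})\,d\rho_\eps(s)$, we get
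$$|\omega_\eps(w)|\le C+C\int\log^+\frac1{|w-s|}\,d\rho_\eps(s).$$
This is bounded uniformly in $\eps$, because $L_\eps\ge0$. The subharmonic functions $\log^+|f_\eps|$ thus have bounded integrals, so the $f_\eps$ form a normal family. No limit vanishes identically, since $v$ is not constant near $r_0$. By Hurwitz's theorem, $|q_\eps|\ge c>0$ near $r_0$ for small $\eps$. Now \eqref{qreal} shows that $v$ is bi-Lipschitz near $r_0$. Together with \eqref{limA} it gives $1-\tau_*\ge4c$ near $v(r_0)$.

(ii) On a gap, $L$ is continuous and positive, so (i) applies. The function $N$ takes different values on different gaps.

(iii) The inequality $|\Re S_{1,0}|\le L$ holds in $\St$ for the smoothed data, hence also in the limit. For almost every $r$, the Cauchy integrals $P$ and $Q$ have finite nontangential limits, with $P(r)\ne0$. Suppose also that $L(r)=0$. The harmonic functions $L$ and $L+\Re S_{1,0}$ are nonnegative and tend to $0$ at $r$, and their gradients have nontangential limits. The tangential components of these limits must vanish. This means that $\Re P(r)=0$ and $\Re Q(r)=\frac12$, so $\Im P(r)\ne0$. As $w\to r$ vertically, the mean that defines $x(w)$ therefore concentrates at $r$. Hence $x(w)\to v(r)$, and $t(w)\to0$ by \eqref{param}.
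\end{proof}

\subsection{Uniform weights}

As a check, let $b_j=1$. Then $L=0$ and $v(s)=-\tanh(s/2)$ on $\Sigma$, and
$$P=\frac{\cosh(w/2)}{2\sqrt{\sinh^2(w/2)-1}},\qquad Q=\frac12-\frac{\sinh(w/2)}{2\sqrt{\sinh^2(w/2)-1}} .$$
With $y=\tanh(w/2)$, equation \eqref{root} leads to $(x+y)^2=t^2(2y^2-1)$. The discriminant is $4t^2(2t^2+2x^2-1)$, which gives the arctic circle.

\subsection{Independent weights}

\begin{cor}\label{iid}
Let the $b_j$ be independent, identically distributed and not constant, with essential supremum $b_*$. Let $x_*=v(-2\operatorname{arcsinh}b_*)$. There is no gas. Every point $(0,x)$ with $0<|x|<x_*$ has a glassy neighborhood, in which $h=h_0(x)$ with $h_0$ strictly convex. The boundaries of the north and south frozen regions contain horizontal segments through $(0,\pm x_*)$.
\end{cor}

\begin{proof}
The spectrum of $J$ is $[-2b_*,2b_*]$, because $\|J\|\le2b_*$ and arbitrarily long runs of weights close to $b_*$ occur. So $\Sigma$ is an interval, $h_0$ is strictly convex on $[-x_*,x_*]$, and $h_0=|x|/2$ outside. The transfer matrices
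$$\begin{pmatrix}1/b_j&0\\0&b_j\end{pmatrix}\begin{pmatrix}E&-1\\1&0\end{pmatrix}$$
generate a group that contains a hyperbolic diagonal matrix. For $E\ne0$ this group preserves no finite set of directions. By the theorems of Furstenberg and Kifer \cite{FuK}, $L$ is positive and continuous on $\R\setminus\{0\}$; see also \cite{MT}. Now apply Theorem \ref{pinned}(i).
\end{proof}

Thus arbitrarily weak disorder creates an open region in which the limit shape is a curved cylinder. For periodic weights this cannot happen, since the Euler--Lagrange equation is then elliptic at all but finitely many interior slopes \cite{KOS}. The glass is the macroscopic counterpart of the regions found in \cite{MT}, in which $F$ does not depend on $B_1$.

\subsection{Quasi-periodic weights}

Every ergodic Schr\"odinger operator $(\mathcal H\psi)_j=\psi_{j+1}+\psi_{j-1}+V_j\psi_j$ with bounded potential arises from our model. Fix $C>2+\|V\|_\infty$. By contraction, the recursion $y_j=V_j+C-1/y_{j-1}$ has a unique solution with $\inf y_j>1$. Set $b_{2j+1}=\sqrt{y_j}$ and $b_{2j+2}=1/\sqrt{y_j}$. Then $J$ is invertible, and $J^2=\mathcal H+C$ on the even sites. So $\Sigma$ is the preimage of the spectrum of $\mathcal H$ under $s\mapsto4\sinh^2(s/2)-C$, and $L$ is half the Lyapunov exponent of $\mathcal H$. A random shift by $0$ or $1$ makes $b$ stationary and ergodic, so our almost sure statements apply to it.

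\begin{cor}\label{amo}
Take $V_j=2\lambda\cos2\pi(j\alpha+\varphi)$, with $\lambda>0$, $\alpha$ irrational and $\varphi$ uniformly random. The limit shape has infinitely many gaseous facets, with distinct slopes. If $\lambda<1$, the two liquid components touch on the axis $t=0$. If $\lambda>1$, they are at positive distance from each other, and the glass has positive area.
\end{cor}

\begin{proof}
The spectrum of this almost Mathieu operator is a Cantor set \cite{AJ}, of measure $4|1-\lambda|$ when $\lambda\ne1$ \cite{JK}. Its Lyapunov exponent equals $\max(0,\log\lambda)$ on the spectrum and is no smaller elsewhere \cite{BJ}. The first two claims follow from Theorem \ref{pinned}(ii) and (iii). Let $\lambda>1$, and let $\mathcal K$ be the convex hull of $v(\Sigma)$. By Theorem \ref{pinned}(i) and compactness, $\cP$ contains a rectangle $[-c,c]\times\mathcal K$. All liquid points have $x\in\mathcal K$, so they have $|t|>c$. The glass contains $[-c,c]\times v(\Sigma)$, which has positive area because $v$ is locally bi-Lipschitz.
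\end{proof}

\section{Conclusion}\label{concl}

\subsection{Summary}

The limit shape of the Aztec diamond with ergodic layered weights depends on the medium only through the density of states and the mean of $\log b_j$. It is given by \eqref{vel}--\eqref{shape}, and its arctic curves are the envelopes \eqref{lines}. Two features of the periodic theory fail: there can be infinitely many gaseous facets, and there can be a fourth phase. In particular, the metal--insulator transition of the almost Mathieu operator is visible in the macroscopic shape of a random tiling.

\subsection{Open problems}

Our phases and arctic curves are defined by the limit shape. We have not proved that the frozen regions are free of isolated defects, nor derived the lines \eqref{lines} from an escaping path, as the Tangent Method would. The local statistics of the glass and the fluctuations of its boundary are also open. It would be natural to treat other domains, such as hexagons, and weights that are periodic rather than constant along rows. In the latter case several Lyapunov exponents enter, and we expect \eqref{vel} to become a system.

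\end{document}
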